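\documentclass{amsart}
\usepackage{amssymb}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}

\theoremstyle{definition}
\newtheorem{say}[thm]{}
\newtheorem{exmp}[thm]{Example}
\newtheorem{rems}[thm]{Remarks}
\newtheorem{notation}[thm]{Notation}
\newtheorem{prevress}[thm]{Previous results}

\newcommand{\cO}{{\mathcal O}}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\QQ}{{\mathbb Q}}
\newcommand{\fa}{{\mathfrak a}}
\newcommand{\fc}{{\mathfrak c}}
\newcommand{\fp}{{\mathfrak p}}
\newcommand{\map}{\dashrightarrow}
\newcommand{\qtq}[1]{\quad\mbox{#1}\quad}
\DeclareMathOperator{\spec}{Spec}
\DeclareMathOperator{\proj}{Proj}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\sym}{Sym}
\DeclareMathOperator{\coker}{coker}

\begin{document}

\title[Finite generation in families]{Finite generation and small modifications\\ in families of positive characteristic}
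\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $X\to T$ be a 1-parameter family of normal, projective varieties in characteristic $p>0$, and $D$ a Weil divisor on $X$.
We prove that the section ring of $D$ is finitely generated if this holds on the fibers and the volume is constant and positive.
Thus one number decides whether small modifications of the fibers fit together, whatever the singularities are.

Behind this is a criterion that reads off finite generation from the central fiber in codimension 1. Both statements fail in characteristic 0.
\end{abstract}

\maketitle

Let $k$ be an algebraically closed field of characteristic $p>0$, and $O$ the local ring of a smooth $k$-curve at a closed point, with uniformizer $t$ and quotient field $K$. Set $T:=\spec O$.

Every normal, projective model over $T$ of a given $K$-variety is the Proj of a section ring
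$$
R(X,D):=\textstyle\bigoplus_{m\geq 0}H^0\bigl(X,\cO_X(mD)\bigr).
$$
So the construction of a model with prescribed properties is a finite generation problem.
An example is given by the minimal models of Abelian varieties. Assuming that they exist, Koll\'ar relates them to N\'eron models in \cite{Kol25}.
His main tool is a rigidity theorem for the {\it small modifications} of a fixed normal variety, that is, for birational maps that are isomorphisms in codimension 1.
He also notes the lack of existence results for such maps once the singularities are worse than log terminal.

Here we let the variety move, and prove an existence theorem that involves neither the canonical class nor any bound on the singularities.

For a Weil divisor $D$ on a normal, projective variety $V$ of dimension $n$, set
$\vol(D):=\limsup n!\,h^0(V,mD)/m^n$. We call $D$ {\it big} if $\vol(D)>0$.
If in addition $R(V,D)$ is finitely generated, then $V^+:=\proj R(V,D)$ is the {\it ample model} of $D$.
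Subscripts $K$ and $k$ denote generic and central fibers. Weil divisors are restricted to a normal fiber by restricting to its smooth locus and taking the closure.

\begin{thm}\label{main.thm}
Let $X\to T$ be a flat, projective morphism whose central fiber $X_k$ is a normal variety of dimension $n\geq 1$. Let $D$ be a Weil divisor on $X$ whose support does not contain $X_k$.
Assume that $R(X_K,D_K)$ and $R(X_k,D_k)$ are finitely generated, and that
$\vol(D_K)=\vol(D_k)>0$. Then
\begin{enumerate}
\item $R(X,D)$ is a finitely generated $O$-algebra,
\item there is a power $q$ of $p$ such that $z^q$ lifts to $R(X,D)$ for every $z\in R(X_k,D_k)$, and
\item the central fiber of $X^+:=\proj R(X,D)$ is integral, and its normalization is the ample model of $D_k$. The normalization map is a universal homeomorphism and an isomorphism in codimension 1.
\end{enumerate}
\end{thm}

For small modifications this takes the following form.

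\begin{cor}\label{small.cor}
Let $X\to T$ be a flat, projective morphism whose central fiber is a normal variety of dimension $n\geq 1$, and $D$ a Weil divisor whose support does not contain $X_k$.
For $s\in\{K,k\}$ let $\phi_s:X_s\map X_s^+$ be a small modification such that $D_s^+:=(\phi_s)_*D_s$ is $\QQ$-Cartier and ample. The following are equivalent.
\begin{enumerate}
\item $(D_K^+)^n=(D_k^+)^n$.
\item There is a small modification $X\map X^+$ over $T$ on which $D$ becomes an ample $\QQ$-Cartier divisor $D^+$, such that the normalized fibers of $(X^+,D^+)$ are the $(X_s^+,D_s^+)$.
\end{enumerate}
Both hold in the following case.
\begin{enumerate}\setcounter{enumi}{2}
\item $D$ is Cartier along an open subset $U\subset X_k$ that $\phi_k$ maps isomorphically onto the complement of a closed subset of codimension $\geq 3$ in $X_k^+$.
\end{enumerate}
\end{cor}

Finite generation theorems for $n$-folds now give results in dimension $n+1$.
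The next one needs no resolution of the 4-fold $X$, and $K_{X/T}+\Delta$ need not be $\QQ$-Cartier.

\begin{cor}\label{can.cor}
Assume that $p>5$. Let $X\to T$ be a flat, projective morphism whose central fiber is a normal 3-fold, and $\Delta$ an effective $\QQ$-divisor not containing $X_k$.
Assume that the geometric fibers of $(X,\Delta)$ are klt pairs of log general type, with the same log canonical volume.

Then the log canonical ring of $(X,\Delta)$ over $T$ is finitely generated. The normalized central fiber of its Proj is the canonical model of $(X_k,\Delta_k)$.
\end{cor}

\begin{prevress}\label{prev.res}
If $D$ is Cartier and semiample on the fibers, then (\ref{main.thm}.1) follows from a theorem of Cascini and Tanaka \cite[1.1]{CT20}, which builds on \cite{Kee99}. Their theorem allows any excellent base of characteristic $p$ and arbitrary fibers; see \cite{Wit21} for mixed characteristic.
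In that case the ample model is obtained by contracting $X$. In Theorem~\ref{main.thm} there is no birational model given in advance on which $D$ has a nef positive part.

For the log canonical class of log canonical fibers in characteristic 0, the criterion by constant volume is due to Koll\'ar \cite[Thm.6]{Kol15}.
If the $\phi_s$ are isomorphisms, then (\ref{small.cor}.3) is a Lefschetz-type statement for local Picard groups, as in \cite[XI]{SGA2} and \cite{BdJ14}.

Lifting finite generation from a divisor is the main step in the construction of flips in \cite{HM10}, where it is done with vanishing theorems.
The minimal model program for families of 3-folds in characteristic $p>5$ is studied in \cite{HW23, BBF23}, in part assuming resolution of 4-folds.
The examples in \cite{Bri25} show that in characteristic $p$ sections need not lift, and that the normalization map in (\ref{main.thm}.3) need not be an isomorphism, even for terminal pairs.
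\end{prevress}

\begin{rems}\label{main.rems}{\ }

(\ref{main.rems}.1) Theorem~\ref{main.thm} is false in characteristic 0, already for smooth families of ruled surfaces (\ref{char0.exmp}). The assumption on the generic fiber cannot be dropped (\ref{generic.exmp}).

(\ref{main.rems}.2) We do not prove that Abelian varieties have minimal models in characteristic $p$.
Theorem~\ref{tech.thm} allows arbitrary central fibers, and turns the existence of a model with prescribed components into a problem in one dimension less; see (\ref{models.say}). That problem is left open.

(\ref{main.rems}.3) The one recent result that we use is the envelope theorem of Fang, Han and Xia \cite{FHX26}, stated in (\ref{env.thm}).

(\ref{main.rems}.4) The proof does not cover mixed characteristic. We need that $a\equiv b \bmod t$ implies $a^q\equiv b^q\bmod t^q$. In mixed characteristic the precision grows only like $\log q$.
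\end{rems}

\section{Main technical theorem}\label{tech.sec}

\begin{notation}\label{tech.not}
Until the end of Section~\ref{lift.sec}, $\pi:X\to T$ is a flat, projective morphism of relative dimension $n\geq 1$, such that $X$ is normal and $\pi_*\cO_X=\cO_T$. The central fiber may be reducible and nonreduced.
We fix a Weil divisor $D$ on $X$ such that $D_K$ is big and $R(X_K,D_K)$ is finitely generated. Set
$$
R:=R(X,D),\qquad R_K:=R[1/t]=R(X_K,D_K) \qtq{and} \bar R:=R/tR.
$$
Thus $R$ is an integrally closed, graded domain, each $R_m$ is a finite, free $O$-module, and $\dim R_K=n+1$.

A graded $k$-algebra $B=\bigoplus_{m\geq 0}B_m$ is {\it pure of dimension $n+1$} if it is finitely generated, $B_0=k$, and $\dim B/\fp=n+1$ for every associated prime $\fp$.
\end{notation}

Theorem~\ref{main.thm} is deduced in (\ref{main.thm.pf}) from the next result, which is proved in (\ref{tech.thm.pf}).

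\begin{thm}\label{tech.thm}
With the notation of (\ref{tech.not}), the following are equivalent.
\begin{enumerate}
\item $R$ is a finitely generated $O$-algebra.
\item $\bar R$ is a graded subalgebra of an algebra $B$ that is pure of dimension $n+1$, and
$$\dim_k\bigl(B_m/\bar R_m\bigr)=o(m^{n-1}).$$
\end{enumerate}
Moreover, for every such $B$ there is a power $q$ of $p$ such that $z^q\in\bar R$ for all $z\in B$.
\end{thm}

Informally, (\ref{tech.thm}.2) says that the central fiber of the ample model agrees with a projective scheme in codimension 1. The bound $o(m^{n-1})$ cannot be weakened to $O(m^{n-1})$; see (\ref{sharp.exmp}).

\begin{say}[Models of a fixed variety]\label{models.say}
The assumptions of (\ref{tech.not}) on $D$ hold whenever $D_K$ is ample. This is the case that arises when looking for models of a given variety $A_K$.
Indeed, let $X$ and $Y$ be normal, projective models of $A_K$ such that every component of $Y_k$ appears on $X$. Then $Y=\proj R(X,D)$, where $D$ is the pull-back of an ample divisor by $X\map Y$.
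By Theorem~\ref{tech.thm}, a candidate $D$ defines a model iff $\bar R$ satisfies (\ref{tech.thm}.2).
\end{say}

\begin{say}[Outline of the proof]\label{outline.say}
Take a homogeneous $z\in B$. Away from a subset of codimension 2, it has local liftings. As in \cite{Kee99}, their $q$th powers glue modulo $t^q$, giving an approximate section $\alpha$.
There is no vanishing theorem to lift $\alpha$. However, the obstruction lives in a small module.
By a count in the style of Siegel's lemma, we find coprime elements $c_1,c_2$ such that $c_1\alpha$ and $c_2\alpha$ lift, up to a moderate power of $t$.
Then we divide by $c_1$. The division is done in a finitely generated subring that approximates $R$.
Each step loses some precision, but the total loss is about $q/2$.

If $R$ is already known to be finitely generated, then the last claim of Theorem~\ref{tech.thm} is a form of Grothendieck's connectedness theorem \cite[XIII.2.1]{SGA2}.
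\end{say}

\section{Approximating section rings}\label{approx.sec}

By a divisorial valuation we mean a positive rational multiple of the order of vanishing along a prime divisor on a normal birational model.
The envelope conjecture of \cite{BJ22} is proved in every characteristic in \cite{FHX26}, following \cite{Wu26}. We need it in the following form.

\begin{thm}[Fang--Han--Xia]\label{env.thm}
Let $Y$ be a normal, projective $k$-variety and $H$ an ample line bundle. For $m\geq m_0$ let $\fa_m\subset\cO_Y$ be nonzero ideal sheaves such that $\fa_m\otimes H^m$ is globally generated. Set $\lambda(v):=\inf_m v(\fa_m)/m$.

Then there are nonzero ideal sheaves $\fc_i$, line bundles $N_i$ and positive integers $\ell_i$ such that
\begin{enumerate}
\item $\fc_i\otimes N_i$ is globally generated,
\item $c_1(N_i)/\ell_i$ converges to $c_1(H)$ in $N^1(Y)_{\mathbb R}$, and
\item $v(\fc_i)/\ell_i$ increases to $\lambda(v)$ for every divisorial valuation $v$.
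\end{enumerate}
\end{thm}

Here is the translation. The $v\mapsto -v(\fa_m)/m$ are homogeneous Fubini--Study functions for $H$.
By the main theorem of \cite{FHX26}, the upper semicontinuous regularization of their supremum is $H$-plurisubharmonic. It is homogeneous, and equals $-\lambda$ at divisorial valuations by \cite[5.6]{BJ22}.
Every such function is a decreasing limit of homogeneous Fubini--Study functions whose classes converge to $c_1(H)$; see \cite[Sec.2.2]{FHX26}. These are the $v\mapsto -v(\fc_i)/\ell_i$.

\begin{prop}\label{approx.prop}
With the notation of (\ref{tech.not}), let $\epsilon>0$ be rational.
There is a finitely generated, normal, graded $O$-subalgebra $R'\subset R$ such that
$$
t^{\lceil \epsilon m\rceil}R_m\subset R' \qtq{for every} m.
$$
It can be chosen to contain any given finite set of homogeneous elements of $R$.
\end{prop}

Proof. Let $A\subset R$ be a finitely generated, graded subalgebra such that $R_K$ is finite over $A[1/t]$. Its integral closure in $R$ is graded and normal, and it is finitely generated since $O$ is excellent.
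It is thus enough to find a $d$ such that every $t^{\lceil \epsilon m\rceil}R_m$ is integral over $O[R_d]$.
For this we may replace $D$ by a multiple, so assume that $R_K$ is generated in degree 1.

Let $Y_T$ be the normalization of $\proj O[R_1]\subset \PP^N_T$, and $M$ the pull-back of $\cO(1)$.
Then $Y_T$ is birational to $X$, and $H^0(Y_K,M^m)=(R_K)_m$.
Call a divisorial valuation $v$ {\it vertical} if it extends the valuation of $O$, so $v(t)=1$.
For $s\in (R_K)_m$ we compute $v(s)$ using a local generator of $M^m$ at the center of $v$. Let $v(R_m)$ be the minimum of $v$ on $R_m$. Note that $v(R_1)=0$.

Let $v_j$ be the vertical valuations given by the components of $X_k$. There are rational numbers $b_j\geq 0$ such that
$$
R_m=\bigl\{s\in (R_K)_m : v_j(s)\geq -mb_j \mbox{ for every } j\bigr\}.
\eqno{(\ref{approx.prop}.1)}
$$
Since $D$ is bounded above by a Cartier divisor, $v(R_m)/m$ is bounded below for each fixed $v$. Applying this to the components of $Y_k$, we get an integer $a\geq 0$ such that $t^{am}R_m\subset H^0(Y_T,M^m)$ for every $m$.
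These sections generate $\fa_m\otimes M^m$ for an ideal sheaf $\fa_m$ that contains $t^{am}$.

Let $C$ be the smooth, projective curve with function field $K$, and $Y$ the normalization of the closure of $\proj O[R_1]$ in $\PP^N\times C$.
Set $H:=\cO_Y(1)\otimes\cO_Y\bigl((a+1)Y_k\bigr)$. Then $H$ and $H(-aY_k)$ are ample, and $H$ restricts to $M$ on $Y_T$.
View $\fa_m$ as an ideal sheaf on $Y$ containing $\cO_Y(-amY_k)$.
For $m\gg 0$ the sheaf $H^m(-amY_k)$ is globally generated and its $H^1$ vanishes. So every element of $t^{am}R_m$ agrees modulo $t^{am}$ with a global section of $H^m$. Therefore $\fa_m\otimes H^m$ is globally generated, and (\ref{env.thm}) applies.

Since $v(R_m)$ is subadditive in $m$, for vertical $v$ we have
$$
\lambda(v)=a+\mu(v),\qtq{where} \mu(v):=\inf_{m\geq 1}\frac{v(R_m)}{m}\in[-a,0].
$$
Also, $\mu(v_j)\geq -b_j$.
Set $\delta:=\epsilon/(1+a)$. Choose $i$ so large that $(1+\delta)c_1(H)-c_1(N_i)/\ell_i$ is ample, and $v_j(\fc_i)/\ell_i\geq \lambda(v_j)-\delta$ for every $j$.
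Passing to a power of $\fc_i$, we get an ideal sheaf $\fc$ and integers $\ell$ and $d=(1+\delta)\ell$, such that $\fc\otimes H^d$ is globally generated,
$$
v_j(\fc)\geq \ell(a-b_j-\delta)\mbox{ for every $j$,} \qtq{and} v(\fc)\leq \ell\bigl(a+\mu(v)\bigr) \mbox{ for every vertical $v$.}
$$
By the first inequality and (\ref{approx.prop}.1), $t^{-(a-\delta)\ell}s\in R_d$ for every section $s$ of $\fc\otimes H^d$.
The second inequality now gives that
$$
\frac{v(R_d)}{d}\leq \frac{\mu(v)+\delta}{1+\delta}\leq \mu(v)+\epsilon \qtq{for every vertical $v$.}
\eqno{(\ref{approx.prop}.2)}
$$

Let $R'$ be the integral closure of $O[R_d]$ in $R$, and take $u\in t^{\lceil \epsilon m\rceil}R_m$.
Since $R'$ is normal and $R'[1/t]=R_K$, it remains to check that $u\in R'_{\fp}$ for every height 1 prime $\fp\ni t$.
Such a $\fp$ corresponds to a component of the central fiber of $\proj R'$; let $v$ be its vertical valuation.
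Pick $x\in R_d\setminus\fp$. Then $v(x)=v(R_d)$, so $v(u^d/x^m)\geq 0$ by (\ref{approx.prop}.2). Thus $u^d\in R'_\fp$, hence $u\in R'_\fp$. \qed

\section{Lifting Frobenius powers}\label{lift.sec}

We start with two lemmas. The first says that a linear system of small codimension has no fixed divisor. It is important that the bound does not depend on the divisor.

\begin{lem}\label{avoid.lem}
Let $A$ be a finitely generated, graded $k$-algebra of dimension $n+1$ with $A_0=k$. Choose $r$ such that $\bigoplus_{\ell}A_{r\ell}$ is generated by $A_r$.
Let $W\subset A_{r\ell}$ be a subspace of codimension $<\binom{\ell+n-1}{n-1}$.

Then there are $c_1,c_2\in W$ such that $\dim A/(c_1)\leq n$ and $\dim A/(c_1,c_2)\leq n-1$.
\end{lem}

Proof. Let $\fp$ be a homogeneous prime with $\dim A/\fp\geq n$. Then $A/\fp$ has $n$ algebraically independent elements of degree $r$, so
$\dim_k(A/\fp)_{r\ell}\geq \binom{\ell+n-1}{n-1}$. Thus $W\not\subset\fp$.
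Since $k$ is infinite, we can choose $c_1\in W$ outside the finitely many $(n+1)$-dimensional primes of $A$, and then $c_2\in W$ outside the finitely many $n$-dimensional primes of $A/(c_1)$. \qed

\medskip
The second is a uniform division property, in the spirit of Faltings's annihilator theorem \cite{Fal78}.

\begin{lem}\label{div.lem}
Let $R'$ be as in (\ref{approx.prop}). There is an integer $e\geq 0$ with the following property.

Let $c_1,c_2\in R'$ satisfy $\dim R'/(t,c_1,c_2)\leq n-1$. Let $q\geq 1$ and $u\in R'$ be such that $c_2u\in (c_1,t^q)$. Then $t^eu\in(c_1,t^q)$.
\end{lem}

Proof. Lifting a homogeneous system of parameters of $R'/tR'$, we get a polynomial ring $P=O[x_0,\dots,x_n]$ over which $R'$ is finite.
Since $R'$ is normal, it is a reflexive $P$-module. So there is an exact sequence
$$
0\to R'\to F_0\stackrel{\partial}{\to} F_1,
$$
where the $F_i$ are finite, free $P$-modules. As $F_0/R'$ is torsion free, $R'/t^qR'$ injects into $F_0/t^qF_0$.
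Choose $e$ such that $t^e$ kills the $t$-power torsion of $\coker\partial$.

Write $c_2u\equiv c_1w\bmod t^q$. Then $u/c_1$ and $w/c_2$ glue to a regular function $\beta$ on $\spec (R'/t^qR')\setminus V(c_1,c_2)$, and $c_1\beta=u$.
The image $Z$ of $V(c_1,c_2)$ has codimension $\geq 2$ in the Cohen--Macaulay scheme $\spec (P/t^qP)$.
So sections of $F_i/t^qF_i$ extend uniquely across $Z$.
Hence, outside $Z$, $\beta$ is the class of some $f\in F_0$, and $\partial f=t^qy$ for some $y\in F_1$.

By the choice of $e$, we have $t^ey=\partial f'$ for some $f'\in F_0$. Then $s:=t^ef-t^qf'$ is in $\ker\partial=R'$, and its class is $t^e\beta$.
So the class of $c_1s-t^eu$ in $R'/t^qR'\subset F_0/t^qF_0$ vanishes outside $Z$, hence it is 0. \qed

\begin{say}[Proof of Theorem~\ref{tech.thm}]\label{tech.thm.pf}
If $R$ is finitely generated, then $\bar R$ is pure of dimension $n+1$ since $R$ is a normal domain. So we can take $B=\bar R$.

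Conversely, let $B$ be as in (\ref{tech.thm}.2), with homogeneous generators $z_1,\dots,z_h$ of positive degrees.
We show that $z_j^q\in\bar R$ for all large powers $q$ of $p$.
This implies the last claim of the theorem. It also shows that $B$, and hence $\bar R$, is a finite module over $k[z_1^q,\dots,z_h^q]$. So $\bar R$ is finitely generated, and then so is $R$, by Nakayama's lemma applied to each $R_m$.

\medskip
{\it Step \ref{tech.thm.pf}.1: Approximate sections.}
The subspace
$$
\{g\in \bar R_d: gz_j\in\bar R \mbox{ for every } j\}\subset B_d
$$
has codimension $o(d^{n-1})$. By (\ref{avoid.lem}), for a suitable $d$ it contains elements $g_1,g_2$ such that $\dim B/(g_1)\leq n$ and $\dim B/(g_1,g_2)\leq n-1$. We use the same letters for homogeneous liftings to $R$.
Since $B$ is pure, $g_1$ is a non-zerodivisor on $B$, hence on $\bar R$, and so on every $R/t^iR$. Define graded rings
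$$
\Gamma_i:=\bigl\{x\in (R/t^iR)[1/g_1]: g_2^{\ell}x\in R/t^iR \mbox{ for some }\ell\bigr\}\ \supset\ R/t^iR.
$$

Let $Q\subset B$ be a graded Noether normalization. Then $B$ is a torsion free $Q$-module; let $B^{**}$ be its reflexive hull.
For $x\in\Gamma_1$, the ideal $\{f\in Q: fx\in B\}$ contains $Q\cap(g_1^\ell,g_2^\ell)B$ for some $\ell$, so it has height $\geq 2$. Thus $\Gamma_1\subset B^{**}$.
Since the support of $B^{**}/B$ has codimension $\geq 2$, we get that
$$
\gamma(d):=\dim_k\bigl(\Gamma_1/\bar R\bigr)_d=o(d^{n-1}).
$$

The sequence $0\to\Gamma_{i-1}\stackrel{t}{\to}\Gamma_i\to\Gamma_1$ is exact. Indeed, an element of the kernel on the right is $ty$ for some $y\in (R/t^{i-1}R)[1/g_1]$. The element $g_2^\ell ty\in R/t^iR$ maps to 0 in $\bar R\subset\bar R[1/g_1]$, so it is divisible by $t$ in $R/t^iR$. Thus $g_2^\ell y\in R/t^{i-1}R$.
Since $R_d$ is a free $O$-module, induction on $i$ gives that
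$$
\dim_k\bigl(\Gamma_i\big/(R/t^iR)\bigr)_d\leq i\,\gamma(d).
\eqno{(\ref{tech.thm.pf}.2)}
$$

Now let $z$ be one of the $z_j$, and $m$ its degree. Let $a_1,a_2\in R$ be homogeneous liftings of $g_1z$ and $g_2z$.
Then $g_2a_1-g_1a_2\in tR$. For every power $q$ of $p$, it follows that $g_2^qa_1^q-g_1^qa_2^q\in t^qR$. Therefore
$$
\alpha:=(a_1/g_1)^q \qtq{is in} (\Gamma_q)_{qm},
$$
and it reduces to $z^q$ modulo $t$. This is the only place where the characteristic is used.

\medskip
{\it Step \ref{tech.thm.pf}.3: The subring.}
Apply (\ref{approx.prop}) with $\epsilon=\frac1{4(m+4)}$, and choose $R'$ to contain $g_1$ and liftings of all the $g_1z_j$.
Set $A:=R'/tR'$. It has the same Hilbert function as $R_K$, so $\dim A=n+1$.
Fix $r$ for $A$ as in (\ref{avoid.lem}), and $e$ for $R'$ as in (\ref{div.lem}). None of these depend on $q$.

The map $A[1/g_1]\to B[1/g_1]$ is surjective. So the preimage in $A$ of any associated prime of $B$ has dimension $n+1$.
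Thus, if $c\in R'$ and $\dim A/(c)\leq n$, then $c$ is a non-zerodivisor on $B$, hence also on $(R/t^qR)[1/g_1]$.

\medskip
{\it Step \ref{tech.thm.pf}.4: Multiples of $\alpha$ that lift.}
For $q\geq r$ let $d$ be a multiple of $r$ with $q\leq d\leq 2q$. Let $J\subset R'_d$ be the kernel of the $O$-linear map
$$
R'_d\to \bigl(\Gamma_q\big/(R/t^qR)\bigr)_{d+qm},\qquad c\mapsto c\alpha.
$$
Choose a basis $\{w_i\}$ of $R'_d$ such that $\{t^{e_i}w_i\}$ is a basis of $J$.
By (\ref{tech.thm.pf}.2), $\sum e_i\leq q\,\gamma(d+qm)$. So $e_i>q/4$ holds for at most $4\gamma(d+qm)$ indices.
The other $w_i$ span a subspace of $A_d$ of codimension at most $4\gamma(d+qm)$.
Since $d+qm\leq (m+1)d$, this is $o(d^{n-1})$ as $q\to\infty$.

Thus (\ref{avoid.lem}) applies for $q\gg 0$. Setting $a:=\lfloor q/4\rfloor$, we get $c_1,c_2\in R'_d$ such that
$$
t^ac_1,\ t^ac_2\in J,\qquad \dim A/(c_1)\leq n \qtq{and} \dim A/(c_1,c_2)\leq n-1.
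$$
Choose $\sigma_1,\sigma_2\in R_{d+qm}$ whose classes modulo $t^q$ are $t^ac_1\alpha$ and $t^ac_2\alpha$.

\medskip
{\it Step \ref{tech.thm.pf}.5: Division.}
The class of $c_2\sigma_1-c_1\sigma_2$ in $R/t^qR\subset\Gamma_q$ is 0. So
$c_2\sigma_1-c_1\sigma_2=t^q\rho$ for some $\rho\in R_{2d+qm}$.
The degrees of $\sigma_1,\sigma_2$ and $\rho$ are at most $(m+4)q$. Set $b:=\lceil q/4\rceil$. By the choice of $\epsilon$,
$$
c_2\,(t^b\sigma_1)=c_1\,(t^b\sigma_2)+t^q\,(t^b\rho)
$$
is an equation in $R'$. By (\ref{div.lem}) there is an $s\in R'_{qm}$ such that $t^{e+b}\sigma_1\equiv c_1s\bmod t^q$.

Set $N:=a+b+e$; then $N<q$ for $q\gg 0$.
In $(R/t^qR)[1/g_1]$ we have $c_1s=t^Nc_1\alpha$. We may cancel $c_1$ by (\ref{tech.thm.pf}.3), so $s=t^N\alpha$.
In particular, $s$ is 0 in $(R/t^NR)[1/g_1]$, so $s=t^Ns'$ for some $s'\in R_{qm}$.
Then $s'\equiv\alpha\bmod t^{q-N}$. Thus $z^q$ is the class of $s'$ in $\bar R$. \qed
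\end{say}

\section{Volumes and ample models}\label{vol.sec}

Theorem~\ref{tech.thm} asks for the two leading terms of the Hilbert functions of the fibers to agree. The volume gives only the first one.
In the spirit of \cite{Kol15}, we show that for normal fibers the second one then agrees as well.

\begin{lem}\label{rr.lem}
Let $V$ be a normal, projective variety of dimension $n$ over an algebraically closed field, and $D$ a big Weil divisor such that $R(V,D)$ is finitely generated.
Write $G^+$ for the birational transform on $V^+$ of a Weil divisor $G$. Then
$$
h^0(V,mD+G)=\frac{\vol(D)}{n!}\,m^n+\frac{\bigl(G^+-\tfrac12K_{V^+}\bigr)\cdot (D^+)^{n-1}}{(n-1)!}\,m^{n-1}+O(m^{n-2}).
$$
Furthermore, $D^+$ is $\QQ$-Cartier and ample, and $(K_V)^+=K_{V^+}$.
\end{lem}

Proof. Choose $r$ such that $R(V,rD)$ is generated in degree 1, and let $A$ be the corresponding ample Cartier divisor on $V^+$.
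Let $g:W\to V$ and $h:W\to V^+$ be the projections from the normalized graph; both are birational.
Set $M:=h^*A$. Then $rD\sim g_*M+F$ for some $F\geq 0$, and $H^0(W,mM)=H^0(V,mrD)$ for every $m\geq 0$.

Let $E\subset W$ be a prime divisor that is either $g$-exceptional, or the transform of a component of $F$.
Then $h^0(W,mM+E)=h^0(W,mM)$ for $m\geq 1$. So $h_*\cO_W(E)=\cO_{V^+}$, and $E$ is $h$-exceptional.
Thus every prime divisor of $V^+$ comes from $V$, $(K_V)^+=K_{V^+}$, and $rD^+\sim A$.

Let $\tilde G\subset W$ be the birational transform of $G$. We have inclusions
$$
H^0\bigl(V^+,h_*\cO_W(\tilde G)(mA)\bigr)\subset H^0(V,mrD+G)\subset H^0\bigl(V^+,\cO_{V^+}(G^+)(mA)\bigr).
$$
The sheaves $h_*\cO_W(\tilde G)\subset \cO_{V^+}(G^+)$ agree in codimension 1. So the two leading terms of their Hilbert polynomials are the same, and these are given by Riemann--Roch \cite[18.3]{Ful98}.
This proves the formula when $m$ is a multiple of $r$, with $\vol(D)$ replaced by $(D^+)^n$. Applying it to $G+iD$ for $0\leq i<r$ gives it for every $m$, and hence also that $\vol(D)=(D^+)^n$. \qed

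\begin{say}[Proof of Theorem~\ref{main.thm}]\label{main.thm.pf}
Since $X_k$ is a normal variety, $X$ is normal, $H^0(X,\cO_X)=O$, and the geometric generic fiber is a normal variety. So we are in the setting of (\ref{tech.not}).

Let $G$ be a Weil divisor on $X$ not containing $X_k$. Restriction gives an injection of $H^0(X,mD+G)/(t)$ into $H^0(X_k,mD_k+G_k)$. Thus $\bar R$ is a subalgebra of $B:=R(X_k,D_k)$, and
$$
h^0(X_K,mD_K+G_K)\leq h^0(X_k,mD_k+G_k).
\eqno{(\ref{main.thm.pf}.1)}
$$
Let $\kappa_K$ and $\kappa_k$ be the values of $K_{V^+}\cdot(D^+)^{n-1}$ for the two geometric fibers.
Expand both sides of (\ref{main.thm.pf}.1) using (\ref{rr.lem}). The leading terms agree by assumption.
For $G=0$ the next terms give that $-\kappa_K\leq -\kappa_k$. For $G=K_{X/T}$ they give that $\kappa_K\leq\kappa_k$. So $\kappa_K=\kappa_k$, and
$$
\dim_k (B_m/\bar R_m)=h^0(X_k,mD_k)-h^0(X_K,mD_K)=O(m^{n-2}).
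\eqno{(\ref{main.thm.pf}.2)}
$$
Since $B$ is a finitely generated domain of dimension $n+1$, Theorem~\ref{tech.thm} gives (\ref{main.thm}.1--2).

In particular, $\proj B\to\proj\bar R$ is a finite, universal homeomorphism of integral schemes. It is an isomorphism in codimension 1 by (\ref{main.thm.pf}.2), and its source is normal. This is (\ref{main.thm}.3). \qed
\end{say}

\begin{say}[Proof of Corollary~\ref{small.cor}]\label{small.cor.pf}
The rings $R(X_s,D_s)=R(X_s^+,D_s^+)$ are finitely generated, and $\vol(D_s)=(D_s^+)^n$.
If (\ref{small.cor}.1) holds, then take $X^+$ from Theorem~\ref{main.thm}. The map $X\map X^+$ is small on the generic fibers. The two central fibers are prime divisors that define the same valuation. This gives (\ref{small.cor}.2).
The converse holds since intersection numbers are constant in flat families, and the central fiber of $X^+$ is generically reduced.

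For (\ref{small.cor}.3) we use the following case of Grothendieck's finiteness theorem \cite[VIII.2.3]{SGA2}.
Let $Y$ be a normal, integral scheme, projective over $k$ or $T$, and $j:Y^\circ\hookrightarrow Y$ an open subset whose complement has codimension $\geq 3$. If $F$ is a reflexive sheaf on $Y^\circ$, then $j_*F$ and $R^1j_*F$ are coherent.

Since $\phi_k$ is small, the complement of $X^\circ:=X_K\cup U$ has codimension $\geq 3$ in $X$.
Thus $H^0(X^\circ,mD)=R_m$, and $N_m:=H^1(X^\circ,mD)$ is a finite $O$-module.
The cohomology sequence of
$$
0\to\cO_{X^\circ}(mD)\stackrel{t}{\to}\cO_{X^\circ}(mD)\to\cO_U(mD_k)\to 0
$$
shows that
$$
h^0(X_k,mD_k)-h^0(X_K,mD_K)=\dim_k\ker\bigl(N_m\stackrel{t}{\to} N_m\bigr)\leq\dim_k N_m/tN_m\leq h^1(U,mD_k).
$$
Now view $U$ as an open subset $j:U\hookrightarrow X_k^+$. The sheaf $R^1j_*\cO_U$ is coherent, and its support has dimension $\leq n-3$.
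So $h^1(U,mD_k)=O(m^{n-3})$ when $mD_k^+$ is Cartier, by Serre vanishing. Hence the volumes agree. \qed
\end{say}

\begin{say}[Proof of Corollary~\ref{can.cor}]\label{can.cor.pf}
By \cite[1.3]{Bir16}, the log canonical ring of a projective, klt 3-fold pair of log general type, over an algebraically closed field of characteristic $>5$, is finitely generated.
Finite generation descends from $\bar K$ to $K$. So Theorem~\ref{main.thm} applies to $D:=r(K_{X/T}+\Delta)$, where $r\Delta$ is integral. \qed
\end{say}

\section{Examples}\label{exmp.sec}

The first example uses the mechanism found in \cite{Kee99}: in characteristic 0, an infinitesimal deformation of the trivial line bundle has infinite order.

\begin{exmp}[Characteristic 0]\label{char0.exmp}
For this example only, let $k$ have characteristic 0.
Let $C$ be a smooth, projective curve of genus $\geq 2$, and $A$ a line bundle of degree 1 with $H^0(C,A)=0$.
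Let $O$ be the local ring of a point $c\in C$, and $P$ the line bundle on $C\times T$ given by the diagonal minus $\{c\}\times T$.
Then $P_k$ is trivial, and its first order deformation class $\xi\in H^1(C,\cO_C)$ is nonzero.
Pick $0\neq\eta\in H^1(C,A^{-1})$, and let
$$
0\to\cO_{C\times T}\to V\to A\boxtimes\cO_T\to 0
$$
be the extension with class $t\eta$. Set $X:=\proj_{C\times T}\sym(V\otimes P)$, and let $D$ be the class of $\cO(1)$. The morphism $X\to T$ is smooth.

The bundle $V_K$ is stable of degree 1, hence ample by \cite{Har71}. So $D_K$ is ample, with volume 1. On the central fiber
$$
H^0(X_k,mD_k)=\textstyle\bigoplus_{j=0}^m H^0(C,A^j).
$$
So $R(X_k,D_k)$ is a polynomial ring in one variable over $R(C,A)$. It is finitely generated, and $\vol(D_k)=1$.

The obstruction to lifting $(s_0,\dots,s_m)$ modulo $t^2$ has a component in $H^1(C,\cO_C)$. It equals $ms_0\xi+\eta\cup s_1=ms_0\xi$.
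Thus $s_0=0$ for every element of $\bar R_m$ with $m>0$.
If $R$ were finitely generated, then $\bar R_m$ would involve only the summands with $j\geq\epsilon m$, for some fixed $\epsilon>0$. This would give $\vol(D_K)\leq 1-\epsilon^2$, a contradiction.

The proof of (\ref{main.thm.pf}.2) works in any characteristic, so Theorem~\ref{tech.thm} fails here as well.
\end{exmp}

\begin{exmp}[The generic fiber]\label{generic.exmp}
Let $E$ be an elliptic curve, $A$ a line bundle of degree 3, and $S$ the projective cone over $(E,A)$.
Let $O$ be the local ring of $E$ at the origin, and $P$ the restriction of the Poincar\'e bundle to $E\times T$.
On $X:=S\times T$ let $D$ be the sum of the hyperplane class and of the cone over $P$. Then
$$
H^0(X_s,mD_s)=\textstyle\bigoplus_{j=0}^m H^0\bigl(E_s,A^j\otimes P_s^m\bigr).
$$
Both volumes are 3, and $D_k$ is an ample Cartier divisor.
However, $P_K$ has infinite order. So over $K$ the summands with $j=0<m$ vanish, and those with $j=1$ give new generators in every degree.
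\end{exmp}

\begin{exmp}[The error term]\label{sharp.exmp}
Assume that $k$ is not algebraic over ${\mathbb F}_p$. Let $E$ be an elliptic curve, and $N$ a divisor of degree 0 and infinite order on it.
Let $X$ be the blow-up of $E\times T$ at a point $x$ of the central fiber, so $X_k=E\cup\PP^1$.
Let $D$ be the sum of the birational transform of $\{x\}\times T$ and of the pull-back of $N$. Then $D_K$ is ample of degree 1.

For $m>0$, every section of $\cO_{X_k}(mD)$ vanishes on $E$. Comparing dimensions, we get that
$$
\bar R=k+u\,k[u,w]\ \subset\ k[u,w]=:B,
$$
where $u=0$ defines the point $E\cap\PP^1$. Thus $\dim_k (B_m/\bar R_m)=1$ for $m>0$, but $R$ is not finitely generated.
Taking the product with $\bigl(\PP^{n-1},\cO(1)\bigr)$ gives such examples with $\dim_k (B_m/\bar R_m)=O(m^{n-1})$ in every relative dimension $n$.
\end{exmp}

\end{document}
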